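\documentclass[oneside]{amsart}
\usepackage{amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem*{thrm*}{Theorem}
\newtheorem{defn}{Definition}[section]
\newtheorem{prop}[defn]{Proposition}
\newtheorem{rmk}[defn]{Remark}
\newtheorem{thrm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lem}[defn]{Lemma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\PP}{\mathbf P}
\newcommand{\HH}{\mathbb H}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\begin{abstract}
For every $c$, we construct Bridgeland stability conditions on the derived category of a complex projective scheme modulo complexes supported in codimension greater than $c$.
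They come from a tower of tilts joining slope stability to Li's stability conditions, and at each level semistable objects satisfy a Bogomolov inequality and a boundedness theorem.
\end{abstract}
\title{Bridgeland stability in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Slope stability sees a projective variety only in codimension one, since rank and degree vanish on sheaves supported in codimension two.
A Bridgeland stability condition sees every closed point, and Li \cite{li} has recently proved that one always exists.
We show that these two notions are the ends of a chain, with one link for each codimension.

Let $X$ be a complex projective scheme of dimension $n$.
Following \cite{cp}, denote by $\Coh_{\leq k}(X)$ the coherent sheaves whose support has dimension at most $k$, and put $\cC_k(X)=\Coh(X)/\Coh_{\leq k-1}(X)$.
Calabrese and Pirisi proved that this quotient remembers a variety exactly up to isomorphism in codimension $c=n-k$.
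It is therefore the natural place to look for a notion of stability in codimension $c$.
\begin{thrm*}
For every $0\leq k<n$, the category $D^b(\cC_k(X))$ admits a Bridgeland stability condition.
\end{thrm*}

These stability conditions are explicit.
Fix an embedding $\iota\colon X\hookrightarrow\PP^N$, with hyperplane class $H$, and an integer $a>0$.
For $E\in D^b(X)$ set
\[
b_0(E)=\int_{\PP^N}\cos(aH)\ch(\iota_*E),\qquad b_{k+1}(E)=b_k(E)-b_k(E(-1)).
\]
Thus $b_k(E)$ is the value of $b_0$ on the restriction of $E$ to a general linear section of codimension $k$.
When $X$ is a smooth variety, it equals $H^k\ch_{n-k}(E)$ plus terms involving lower Chern characters.
\begin{thrm*}
For $a\gg0$ there are noetherian hearts $\Coh(X)=\cA_n,\cA_{n-1},\dots,\cA_0$ in $D^b(X)$ with the following properties.
The function $Z_k=-b_k+ib_{k+1}$ defines a weak stability condition with heart $\cA_{k+1}$.
The objects of $\cA_{k+1}$ on which it vanishes are the sheaves in $\Coh_{\leq k-1}(X)$.
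The heart $\cA_k$ is the tilt of $\cA_{k+1}$ at the value zero of the slope $\mu_k=b_k/b_{k+1}$.
\end{thrm*}
Both statements are contained in Theorem \ref{main}.
In particular, the tilting procedure of Bayer, Macr\`i and Toda can be carried out to the end in every dimension.
Two basic theorems on slope stability then hold at each level (Theorems \ref{bogomolov} and \ref{bounded}).
\begin{thrm*}
For $1\leq k<n$, every $\mu_k$-semistable object $E$ satisfies
\[
b_k(E)^2\geq b_{k-1}(E)\,b_{k+1}(E).
\]
For $0\leq k<n$, the $\mu_k$-semistable objects with finite slope and fixed Hilbert polynomial form a bounded family.
\end{thrm*}
On a smooth variety, the inequality bounds $H^{n-c-1}\ch_{c+1}$ in terms of $\ch_0,\dots,\ch_c$ whenever the slope is finite.
Finally, although $\cC_k(X)$ cannot detect a flip or a flop along a locus of dimension less than $k$, the central charge can: the pair $(\cC_k(X),Z_k)$ determines a normal projective variety (Theorem \ref{gabriel}).

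The proof descends the tower in the unusual direction.
We start from a heart $\cA_0$ supplied by Li's theorem, and tilt it at the sign of $b_1$, then of $b_2$, and so on.
Each step makes the sheaves of one more dimension massless.
The main point is that a certain list of properties of a heart survives this operation, and after $n$ steps those properties force the heart to be $\Coh(X)$.

\subsection*{Previous work}
The problem of finding stability conditions on $D^b(\cC_k(X))$ goes back to Meinhardt and Partsch \cite{mp}, who classified them for $c=1$.
The level $c=2$ is tilt stability \cite{k3,ab,bmt,bms}, extended to singular schemes in \cite{lm}.
The case $c=n$ is due to Li \cite{li}, building on Liu \cite{liu}, and to \cite{lll} for arbitrary projective schemes.
It is the input for everything below.
We know of no earlier construction for $4\leq c<n$.

Cheng and Feyzbakhsh \cite{cf} showed that on a threefold Li's heart is a double tilt of $\Coh(X)$, and deduced an inequality for $\ch_3$.
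The strategy of extracting inequalities from Li's theorem is theirs.
Li, Liu, Perry and Zhao \cite{llpz} prove an inequality for $H^{n-3}\ch_3$ of tilt-semistable objects in any dimension, which is the type of statement needed to reach $c=3$.
Our inequality is not optimal: it is weaker than Bogomolov's for $c=1$ and than theirs for $c=2$, and its interest lies in the range $c\geq3$.
Piyaratne and Toda \cite{pt} axiomatized repeated tilting and proved boundedness on threefolds.
Successive derivatives of the Hilbert polynomial were used as central charges on $\PP^3$ by Mu \cite{mu}.
The idea of studying a heart with a single real function, and of comparing it with its twists, comes from Li's paper \cite{real}.

\subsection*{Conventions}
We work over the complex numbers, and $\iota\colon X\hookrightarrow\PP^N$ is a closed subscheme of dimension $n\geq1$.
We write $\cH^i(E)$ for the cohomology sheaves of $E\in D^b(X)$ and $\HH^i(E)$ for its hypercohomology.
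A \emph{heart} is the heart of a bounded t-structure on $D^b(X)$.
Stability conditions \cite{bridgeland} are required to satisfy the support property.
Multiplying all the $b_k$ by one positive integer, we assume they take integer values.
We will use the following facts about them, which are immediate from the definition.
\begin{itemize}
\item[(B1)] The function $t\mapsto b_k(E(t))$ is a polynomial of degree at most $n$.
For a sheaf $E$, it vanishes identically if $\dim E<k$, and is positive for $t\gg0$ otherwise.
\item[(B2)] The functions $b_0,\dots,b_n$ have the same linear span as the coefficients of the Hilbert polynomial.
\end{itemize}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Hearts and twists}
In this section $\cA$ is a heart, with t-structure $(D^{\leq0},D^{\geq0})$ and cohomology functors $H^i$.
Recall from \cite{hrs} that a torsion pair $(\cT,\cF)$ in $\cA$ determines a tilted t-structure, with aisle
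\[
\cU_\cT=\{E\in D^{\leq0}\mid H^0(E)\in\cT\},
\]
whose heart contains the torsion pair $(\cF[1],\cT)$.
Every aisle between $D^{\leq-1}$ and $D^{\leq0}$ is of this form.
If $\cA$ is noetherian, any class closed under quotients and extensions is a torsion class.

\subsection{Mesh}
The following is the version for a single heart of Li's restriction property \cite{real,li}.
\begin{defn}
We say $\cA$ has \emph{mesh $m$} if $D^{\leq0}(-j)\subset D^{\leq1}$ for $1\leq j\leq m$.
Taking orthogonals, it is equivalent to ask that $D^{\geq1}(j)\subset D^{\geq0}$ for these $j$.
\end{defn}
Our main tool is the Koszul complex of the coordinates of $\PP^N$.
Reading it from either end, any $E\in D^b(X)$ is an iterated extension of copies of
\begin{equation}\label{koszul}
E(-j)[j-1]\quad(j\geq1),\qquad\text{and also of copies of}\qquad E(j)[1-j]\quad(j\geq1).
\end{equation}

\begin{lem}\label{mesh}
Suppose $\cA$ has mesh $m\geq1$, and let $1\leq e\leq m$.
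\begin{enumerate}
\item We have $D^{\leq0}(1)\subset D^{\leq0}$ and $D^{\geq0}(-1)\subset D^{\geq0}$.
\item Any $E\in\cA$ sits in an exact sequence $0\to E'\to E\to E''\to0$ in $\cA$, with $E'(-e)=H^0(E(-e))$ and $E''(-e)\in\cA[-1]$.
\item If $\cT$ is a torsion class with $\cT(-e)\subset\cA$, then $\cU_\cT(-j)\subset D^{\leq0}$ for $j\leq e$.
Hence the tilted heart has mesh $e$, and $\cU_\cT(1)\subset\cU_\cT$.
\end{enumerate}
\end{lem}
\begin{proof}
If $E\in D^{\leq0}$ then $E(-j)[j]\in D^{\leq0}$ for all $j\geq0$, so $E(1)\in D^{\leq0}$ by \eqref{koszul}.
The other inclusion in (1) follows by taking orthogonals.

For (2), the object $E(-e)$ has cohomology in degrees $0,1$.
Twisting its truncation triangle by $\cO(e)$ gives a triangle $E'\to E\to E''$, with $E'$ in degrees $-1,0$ and $E''$ in degrees $0,1$.
The long exact sequence shows that both lie in $\cA$.

For (3), both $D^{\leq-1}(-e)$ and $\cT(-e)$ lie in $D^{\leq0}$, which is contained in $\cU_\cT[-1]$.
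Now apply (1), first to $\cA$ and then to its tilt.
\end{proof}
Part (1) will often be used without comment.

\subsection{Mass}
\begin{lem}\label{degenerate}
Let $\cB$ be a second heart, and suppose that the objects of $\cA$ have $\cB$-cohomology only in two fixed degrees $r,r+1$.
Then $H^i_\cB(E)$ has a finite filtration with factors $H^{i-q}_\cB(H^q(E))$.
\end{lem}
\begin{proof}
Consider the triangle $\tau^{\leq q-1}E\to\tau^{\leq q}E\to H^q(E)[-q]$.
The first term has $\cB$-cohomology in degrees $\leq q+r$ and the last in degrees $\geq q+r$, so all connecting maps vanish.
\end{proof}
Assume now that $\cA$ has mesh $3$, and that $b\colon K_0(D^b(X))\to\mathbf Z$ is a homomorphism which is non-negative on $\cA$.
Put
\[
h^i(E)=b(H^i(E)),\qquad h(E)=\sum_ih^i(E),\qquad\|E\|=h(E)+h(E(-1)).
\]
These functions are subadditive in triangles, and $|b(E)|\leq h(E)$.
Lemma \ref{degenerate}, with $\cB=\cA(-j)$, gives
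\begin{equation}\label{additive}
h(E(j))=\sum_qh\bigl(H^q(E)(j)\bigr)\qquad\text{for }|j|\leq3.
\end{equation}
\begin{lem}\label{mass}
For each integer $t$ there is a constant $C$ such that $\|E(t)\|\leq C\|E\|$ for all $E\in D^b(X)$.
\end{lem}
\begin{proof}
It is enough to find $C$ such that, for all $E$,
\[
h(E)\leq C\bigl(h(E(-1))+h(E(-2))\bigr),\qquad h(E)\leq C\bigl(h(E(1))+h(E(2))\bigr).
\]
By \eqref{additive} we may take $E\in\cA$, so that $h(E)=h^0(E)$.
For $j\geq3$ we have $E(-j)\in D^{\leq j-2}$ and $E(j)\in D^{\geq2-j}$.
Hence only the terms with $j=1,2$ in \eqref{koszul} contribute to $h^0$.
\end{proof}

\subsection{Serre vanishing}
\begin{lem}\label{serre}
Suppose $\cA$ is noetherian, has mesh $1$, and contains all skyscraper sheaves.
Then for any coherent sheaf $F$ we have $F(t)\in\cA$ for $t\gg0$.
\end{lem}
\begin{proof}
We use induction on $\dim F$, the case of dimension zero being given.
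Any sheaf is an iterated extension of twists of structure sheaves of integral subschemes, so let $F=\cO_W$ with $W$ integral of positive dimension.
Let $R$ be the homogeneous coordinate ring of $W$.
A non-zero $g\in R_e$ gives an exact sequence
\[
0\to F(t)\to F(t+e)\to G(t)\to0
\]
with $\dim G<\dim F$.
By induction $G(t)$ lies in $\cA$ for $t\gg0$, and therefore in $D^{\geq0}$ for all $t$.
So $g\colon H^i(F(t))\to H^i(F(t+e))$ is an isomorphism for $i<0$ and all $t$, and an epimorphism for $i>0$ and $t\gg0$.

Fix $i\neq0$ and a non-zero $x\in R_1$.
Since $\cA$ is noetherian, multiplication by $x$ identifies all the $H^i(F(t))$, for $t\gg0$, with a single object $Q$.
As $g$ commutes with $x$, we obtain a linear map $R_e\to\End(Q)$ taking non-zero elements to epimorphisms.
But $\End(Q)$ is finite-dimensional while $\dim R_e$ is unbounded, so $Q=0$.
Only finitely many $i$ need to be considered, because the range of degrees occupied by $F(t)$ is bounded for $t\geq0$.
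\end{proof}

\section{A tower of hearts}
\subsection{Adapted hearts}
\begin{defn}
A heart $\cA$ of mesh $3$ is \emph{$k$-adapted} if the following hold.
\begin{itemize}
\item[(A1)] The category $\cA$ is noetherian.
\item[(A2)] For $E\in\cA$ we have $b_k(E)\geq0$, and if $b_k(E)=0$ then $E(-1)\in\cA$.
\item[(A3)] For any coherent sheaf $F$ we have $F(t)\in\cA$ for $t\gg0$.
\end{itemize}
\end{defn}
By (A2), an object $E\in\cA$ with $b_k(E)=0$ has $b_{k+1}(E)\leq0$.
By (A3), any complex $E$ satisfies
\begin{equation}\label{large}
H^i(E(t))=\cH^i(E)(t)\qquad\text{for }t\gg0.
\end{equation}
Condition (A3) also gives $\Coh(X)\subset D^{\geq0}$.
Taking orthogonals, an object $E\in\cA$ has $\cH^i(E)=0$ for $i>0$, so any map from $E$ to a sheaf factors through $E\to\cH^0(E)$.

Here is the inductive step of the construction.
\begin{prop}\label{step}
For every $e\geq3$ there is an $m\geq e$, depending only on $e$ and $n$, with the following property.
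If $k<n$ and $\cA$ is $k$-adapted of mesh $m$, then $\cA$ has a torsion pair $(\cT,\cF)$ such that $\cA'=\langle\cF,\cT[-1]\rangle$ is $(k+1)$-adapted of mesh $e$.
Moreover $\cT(-e)\subset\cA$, and if $E\in\cA'$ has $b_{k+1}(E)=0$ then $E$ and $E(-1)$ lie in $\cA$.
\end{prop}
To prove it, we first locate the sheaves of small dimension inside an adapted heart.
\begin{lem}\label{massless}
Let $\cA$ be $k$-adapted, and let $\cN=\{E\in\cA\mid b_k(E)=b_{k+1}(E)=0\}$.
\begin{enumerate}
\item The category $\cN$ is a Serre subcategory of $\cA$, and $\cN=\Coh_{\leq k-1}(X)$.
\item If $E\in\cA$ and $F\in\cN$, a map $E\to F$ which is surjective on $\cH^0$ is an epimorphism in $\cA$.
\item We have $\Coh_{\leq k}(X)\subset\cA$.
\end{enumerate}
\end{lem}
\begin{proof}
The objects with $b_k=0$ form a Serre subcategory on which $-b_{k+1}$ is non-negative, so $\cN$ is Serre.
Let $F\in\Coh_{\leq k-1}(X)$.
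Then $F(t)\in\cA$ for $t\gg0$, and $b_k(F(t))=0$ for all $t$.
Descending with (A2), we find $F\in\cN$.
Conversely, let $E\in\cN$, and apply Lemma \ref{mass} with $b=b_k$.
We have $\|E\|=0$, so $h(E(t))=0$ for all $t$.
By \eqref{large} and (B1), all the $\cH^i(E)$ have dimension less than $k$.
They then lie in $\cA$, so they coincide with the $H^i(E)$, and $E$ is a sheaf.
This proves (1).

In (2), the cokernel $C$ lies in $\cN$, so it is a sheaf.
The map $F\to C$ vanishes on the image of $\cH^0(E)$, hence is zero, and $C=0$.

For (3), it suffices to treat a twist $F$ of $\cO_W$, with $W$ integral of dimension $k$.
A power of a linear form embeds $F$ in $F(t)$, with cokernel $G\in\cN$.
For $t\gg0$ we have $F(t)\in\cA$, and $F(t)\to G$ is an epimorphism by (2).
Its kernel is $F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Write $d=b_{k+1}$.
Subobjects and quotients are taken in $\cA$ unless we say otherwise.
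We start with an observation:
\begin{equation}\label{obs}
\text{if $d(Q)\leq0$ for all quotients $Q$ of $E\in\cA$, then $E(-1)\in\cA$.}
\end{equation}
Indeed, Lemma \ref{mesh}(2) for the twist $-1$ gives a quotient $E''$ with $E''(-1)\in\cA[-1]$.
Then $b_k(E''(-1))\leq0$, so $0\geq d(E'')\geq b_k(E'')\geq0$.
By (A2) we get $E''(-1)\in\cA$, hence $E''=0$.

Now define
\begin{align*}
\cT&=\{E\in\cA\mid\text{every quotient $Q$ of $E$ has $d(Q)<0$ or $Q=0$}\},\\
\widetilde\cT&=\{E\in\cA\mid\text{every quotient $Q$ of $E$ has $d(Q)<0$ or $Q\in\cN$}\}.
\end{align*}
Both are closed under quotients and extensions, so they are torsion classes.
By \eqref{obs} and Lemma \ref{mesh}(3), the aisles $\cU_\cT$ and $\cU_{\widetilde\cT}$ are preserved by positive twists.
Let $\cF=\cT^\perp$.

\emph{Step 1: if $E\in\widetilde\cT$, then $\cH^0(E)$ lies in $\cN$ and is a quotient of $E$.}
For $t\gg0$ the sheaf $\cH^0(E)(t)=H^0(E(t))$ belongs to $\widetilde\cT$.
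It has $d\geq0$ by (B1), so it lies in $\cN$.
The claim follows from Lemma \ref{massless}.
In particular $\cH^0(E)=0$ for $E\in\cT$.

\emph{Step 2: $d$ is non-negative on $\cF$.}
Suppose $E\in\cF$ has $d(E)<0$.
Among the subobjects $S\subset E$ with $d(S)<0$, call \emph{minimal} those for which $b_k(S)$ is least.
Let $S$ be minimal and let $Q$ be a quotient of $S$ with $d(Q)\geq0$.
The kernel has $d<0$, so $b_k(Q)=0$, and then $d(Q)=0$.
Thus minimal subobjects lie in $\widetilde\cT$.
By Step 1, $S\to\cH^0(S)$ is an epimorphism onto an object of $\cN$, so its kernel $K$ is again minimal.
Since $\cH^0(K)=0$, no non-zero quotient of $K$ lies in $\cN$.
Hence $K$ is a non-zero subobject of $E$ belonging to $\cT$, which is absurd.

\emph{Step 3: $\cT(-e)\subset\cA$ if $m$ is large.}
Otherwise Lemma \ref{mesh}(2) produces a non-zero $Q\in\cT$ with $Q(-e)\in\cA[-1]$.
For $0\leq t\leq m-e$, the object $Q(t)$ lies in $D^{\geq0}$ because $\cA$ has mesh $m$.
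It also lies in $\cU_\cT$, so $Q(t)\in\cT$ and $d(Q(t))<0$.
The polynomial $p(t)=b_k(Q(t))$ therefore satisfies
\[
p(0)>p(1)>\dots>p(m-e)\geq0,\qquad p(-e)\leq0.
\]
Let $L_0,\dots,L_n$ be the Lagrange polynomials for the nodes $0,\dots,n$.
As $r\to\infty$, the number $L_j(-e/r)$ tends to $1$ for $j=0$ and to $0$ for $j>0$.
Choose an integer $r\geq1$ with $L_0(-e/r)>\sum_{j>0}|L_j(-e/r)|$, and set $m=e+nr$.
Since $\deg p\leq n$, we reach the contradiction
\[
p(-e)=\sum_{j=0}^nL_j(-e/r)\,p(jr)>0.
\]

\emph{Step 4: conclusion.}
The heart $\cA'$ has mesh $e$ by Step 3 and Lemma \ref{mesh}(3).
By Step 1, any sheaf in $\cA$ belongs to $\cF$, which gives (A3) for $\cA'$.
The function $d$ is non-negative on $\cF$ and positive on the non-zero objects of $\cT[-1]$.
So $d\geq0$ on $\cA'$, and an object $E\in\cA'$ with $d(E)=0$ lies in $\cF$.
By Step 2 the quotients of such an $E$ in $\cA$ have $d\leq0$, so $E(-1)\in\cA$ by \eqref{obs}.
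In particular $E(-1)$ has no $\cA'$-cohomology in positive degrees.
It has none in negative degrees by Lemma \ref{mesh}(1).
This proves (A2) for $\cA'$, and the last assertion of the proposition.

For (A1), let $E_1\subset E_2\subset\dots\subset E$ be a chain in $\cA'$.
The integers $d(E_i)$ stabilize, so after dividing by one of the $E_i$ we may assume they vanish.
Then the $E_i$ lie in the torsion class $\cF$ of $\cA'$, and we may replace $E$ by its torsion part.
All the objects $E_i$, $E_{i+1}/E_i$ and $E/E_i$ now belong to $\cF\subset\cA$.
So we have a chain of subobjects in $\cA$, and it stabilizes.
\end{proof}

\subsection{The first heart}
To start the induction we quote the following result.
\begin{thrm}[\cite{li,cf,lll}]\label{input}
Fix $m\geq1$.
For every sufficiently large integer $a$ there is a stability condition $(Z,\cP)$ on $D^b(X)$ with
\[
Z(E)=-\int_{\PP^N}e^{-iaH}\ch(\iota_*E),
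\]
such that all skyscraper sheaves lie in $\cP(1)$, and $\cP(\phi)\otimes\cO(j)\subset\cP((\phi-1,\phi+1))$ for all $\phi$ and $|j|\leq m$.
\end{thrm}
On $\PP^N$ this is Li's stability condition, and the estimate on phases holds for $a>mN/\pi$ by \cite[Theorem 2.4 and proof of Corollary 2.9]{cf}.
For $a\gg0$ one obtains a stability condition on $X$ by declaring $E$ semistable of phase $\phi$ when $\iota_*E$ is.
See \cite[Theorem 6.5]{li} for smooth $X$ and \cite[Part I]{lll} in general.
Both properties pass from $\PP^N$ to $X$.

\begin{cor}\label{tower}
For $a\gg0$ there are hearts $\cA_0,\dots,\cA_n$ such that $\cA_k$ is $k$-adapted and $\cA_{k+1}$ is obtained from $\cA_k$ as in Proposition \ref{step}.
The last one is $\Coh(X)$.
\end{cor}
\begin{proof}
Set $m_n=3$, and let $m_k$ be the integer attached to $e=m_{k+1}$ by Proposition \ref{step}.
These do not depend on $a$.
Apply Theorem \ref{input} with $m=m_0$, and let $\cA_0=\cP((\frac12,\frac32])$.
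This heart has mesh $m_0$.
It is noetherian by \cite[Proposition 5.0.1]{ap}, as $Z$ has discrete image, and it satisfies (A3) by Lemma \ref{serre}.
The function $b_0$ is a positive multiple of $-\operatorname{Re}Z$, so it is non-negative on $\cA_0$ and vanishes only on $\cP(\frac32)$.
For $E\in\cP(\frac32)$, the phases of $E(-1)$ exceed $\frac12$, and they are at most $\frac32$ by Lemma \ref{mesh}(1).
Thus $\cA_0$ is $0$-adapted, and we may apply Proposition \ref{step} $n$ times.
By Lemma \ref{massless}(3) the heart $\cA_n$ contains the heart $\Coh(X)$, so they are equal.
\end{proof}

\section{Stability conditions}
For the rest of the paper we fix the tower of Corollary \ref{tower}.
We write $D_k^{\leq0}$, $H^i_k$, $h^i_k$, $h_k$ and $\|\cdot\|_k$ for the notions attached to $(\cA_k,b_k)$, and $(\cT_k,\cF_k)$ for the torsion pair in $\cA_k$.
Let $0\leq k<n$.
Proposition \ref{step} and Lemma \ref{mesh}(3) give
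\begin{gather}
D_k^{\leq0}\subset D_{k+1}^{\leq0},\qquad D_{k+1}^{\leq0}(-j)\subset D_k^{\leq1}\quad(0\leq j\leq2),\label{sandwich}\\
E\in\cA_{k+1}\text{ and }b_{k+1}(E)=0\quad\Longrightarrow\quad E,E(-1)\in\cA_k.\label{zero}
\end{gather}

\subsection{Slopes}
By \eqref{zero}, the function $Z_k=-b_k+ib_{k+1}$ sends $\cA_{k+1}$ to the union of the upper half-plane and the non-positive real axis.
In other words, it is a weak stability function.
Put $\mu_k=b_k/b_{k+1}$, with value $+\infty$ when $b_{k+1}=0$.
A non-zero $E\in\cA_{k+1}$ is \emph{$\mu_k$-semistable} if $\mu_k(S)\leq\mu_k(E)$ for all non-zero $S\subset E$.
Its non-zero quotients then have slope at least $\mu_k(E)$.

Harder--Narasimhan filtrations exist for the usual reason, which we recall.
The function $b_k$ is bounded above on the subobjects of any $E\in\cA_{k+1}$.
To see this, use induction on $b_{k+1}(E)$, and divide by the largest subobject with $b_{k+1}=0$.
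If $E$ is then zero or semistable the claim is clear.
If not, a destabilizing $S$ has $0<b_{k+1}(S)<b_{k+1}(E)$, and induction applies to $S$ and $E/S$.
Hence the slopes of subobjects attain a maximum, and as $\cA_{k+1}$ is noetherian there is a maximal subobject of that slope.
We divide by it and repeat.

For $s\in\mathbf R$, let $\cU_s$ be the aisle obtained by tilting $\cA_{k+1}$ at the class of objects whose non-zero quotients all have slope greater than $s$.
\begin{lem}\label{cuts}
We have $\cU_0=D_k^{\leq0}$, and $\cU_1\subset D_k^{\leq0}(1)\subset\cU_s$ for all $s<1$.
If $E$ is $\mu_k$-semistable, then
\[
\|E\|_k=|b_k(E)|+|b_k(E)-b_{k+1}(E)|.
\]
\end{lem}
\begin{proof}
Let $j\in\{0,1\}$.
By \eqref{sandwich} the aisle $D_k^{\leq0}(j)$ lies between $D_{k+1}^{\leq-1}$ and $D_{k+1}^{\leq0}$, so it comes from a torsion pair in $\cA_{k+1}$.
The function $f(E)=b_k(E(-j))=b_k(E)-jb_{k+1}(E)$ is non-negative on torsion objects and non-positive on torsion-free ones.
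By \eqref{zero}, objects of infinite slope are torsion.
So non-zero torsion objects have slope $\geq j$ and non-zero torsion-free objects have slope $\leq j$.
This gives $\cU_j\subset D_k^{\leq0}(j)\subset\cU_s$ for $s<j$.
When $j=0$, a torsion object with $b_k=0$ has $b_{k+1}\leq0$ by (A2), so it cannot have slope zero.
Hence $D_k^{\leq0}=\cU_0$.

Let $E$ be semistable, with torsion part $S$ and torsion-free part $Q$.
Then $h_k(E(-j))=f(S)-f(Q)$.
Semistability prevents $f(S)>0>f(Q)$, so one of the two terms vanishes and $h_k(E(-j))=|f(E)|$.
\end{proof}

\subsection{The main theorem}
\begin{thrm}\label{main}
Let $a\gg0$ and $0\leq k<n$.
\begin{enumerate}
\item The function $Z_k$ is a weak stability function on the noetherian heart $\cA_{k+1}$, with Harder--Narasimhan filtrations.
It vanishes exactly on $\Coh_{\leq k-1}(X)$.
\item There is a constant $C$ such that $|b_j(E)|\leq C|Z_k(E)|$ for all $k\leq j\leq n$ and all $\mu_k$-semistable $E$.
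\item The tilt of $\cA_{k+1}$ at $\mu_k=0$ is $\cA_k$, and $\cA_n=\Coh(X)$.
\item The pair $\bigl(Z_k,\cA_{k+1}/\Coh_{\leq k-1}(X)\bigr)$ is a stability condition on $D^b(\cC_k(X))$, with the support property for the lattice defined by $(b_k,\dots,b_n)$.
The structure sheaves of integral subschemes of dimension $k$ are stable of phase one.
\end{enumerate}
\end{thrm}
\begin{proof}
Only the last sentence of (1) is left to prove, and it follows from \eqref{zero} and Lemma \ref{massless}.
For $j\geq k$, the number $b_j(E)$ is a fixed linear combination of the $b_k(E(t))$.
By Lemma \ref{mass} it is bounded by a multiple of $\|E\|_k$, so (2) follows from Lemma \ref{cuts}.
That lemma and Corollary \ref{tower} give (3).

For (4), write $\cN=\Coh_{\leq k-1}(X)$.
By Lemma \ref{massless}, $\Coh_{\leq k}(X)$ is a Serre subcategory of $\cA_{k+1}$, and therefore so is $\cN$.
The triangulated subcategory $D_\cN$ generated by $\cN$ consists of the objects with cohomology in $\cN$, whether cohomology is taken in $\Coh(X)$ or in $\cA_{k+1}$.
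By \cite[Theorem 3.2]{miyachi}, $D^b(\cC_k(X))=D^b(X)/D_\cN$.

A morphism in this quotient is a roof $E\leftarrow G\to E'$ whose left leg has cone in $D_\cN$.
If $E\in D_{k+1}^{\leq0}$, we may replace $G$ by its truncation in $D_{k+1}^{\leq0}$.
So the morphism vanishes when $E'\in D_{k+1}^{\geq1}$, and the t-structure descends.
If $E,E'\in\cA_{k+1}$, both legs then factor through $H^0_{k+1}(G)$.
Hence the exact functor from $\cA_{k+1}/\cN$ to the new heart is full.
It is essentially surjective and kills no non-zero object, so it is an equivalence.

By (1), $Z_k$ is a stability function on $\cA_{k+1}/\cN$.
Subobjects lift to $\cA_{k+1}$, so Harder--Narasimhan filtrations descend.
A semistable object of the quotient has a representative with no non-zero subobject in $\cN$, and this representative is $\mu_k$-semistable.
Thus (2) is the support property.
Finally, if $W$ is integral of dimension $k$, then $\cO_W$ is simple in the Serre subcategory $\Coh_{\leq k}(X)/\cN$, and $b_{k+1}(\cO_W)=0$.
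\end{proof}

\begin{rmk}
One can also reach Li's own heart $\cP((0,1])$.
Replace $\cos(aH)$ by $\sin(aH)/(1-e^{-H})$ in the definition of $b_0$.
Then (B1) and (B2) still hold, and $b_1$ is a positive multiple of $\operatorname{Im}Z$.
The proof of Corollary \ref{tower} shows that $\cP((0,1])$ is $1$-adapted, so the induction may be started at $k=1$.
Hence, for $a\gg0$, Li's heart is obtained from $\Coh(X)$ by $n-1$ tilts at weak stability conditions.
\end{rmk}

\section{Bogomolov's inequality}
\begin{thrm}\label{bogomolov}
Let $1\leq k<n$.
If $E$ is $\mu_k$-semistable, then $b_k(E)^2\geq b_{k-1}(E)\,b_{k+1}(E)$.
\end{thrm}
We first establish the same inequality for objects which are semistable one level down.
There it expresses the fact that twisting by $\cO(-1)$ lowers phases.
\begin{lem}\label{turan}
Let $0\leq k<n$.
If $G$ is $\mu_k$-semistable of finite slope $s$, then $b_{k+1}(G)\geq s\,b_{k+2}(G)$.
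\end{lem}
\begin{proof}
The t-structure with aisle $\cU_r$ has mesh $1$ for every real $r$.
Indeed, \eqref{sandwich} and Lemma \ref{cuts} give
\begin{align*}
\cU_r(-1)&\subset D_k^{\leq0}\subset D_{k+1}^{\leq0}\subset\cU_r[-1]&&\text{if }r\geq1,\\
\cU_r(-1)&\subset D_{k+1}^{\leq0}(-1)\subset D_k^{\leq1}(1)\subset\cU_r[-1]&&\text{if }r<1.
\end{align*}
Now $G$ lies in $\cU_s^\perp$, and in $\cU_r$ for all $r<s$.
So $G(-1)$ lies in $\cU_s^\perp$, by Lemma \ref{mesh}(1), and in $\cU_r[-1]$ for all $r<s$.
Its only cohomology objects are therefore $H^0_{k+1}$, with slopes $\leq s$, and $H^1_{k+1}$, with slopes $\geq s$.
It follows that $b_k-sb_{k+1}$ is non-positive on $G(-1)$.
It vanishes on $G$, and we conclude by subtracting.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bogomolov}]
We may assume $s=\mu_k(E)$ is finite, and we must show $b_{k-1}(E)\leq s\,b_k(E)$.
For $t\in\mathbf R$ write $f_t=b_k-tb_{k+1}$.
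By Lemma \ref{turan}, $f_t$ is non-negative on $\mu_{k-1}$-semistable objects of slope $t$.

If $s=0$, then $E[1]\in\cA_k$ has $b_k=0$.
So $b_{k-1}(E[1])\geq0$ by \eqref{zero}, as required.

Suppose $s>0$, so that $E\in\cF_k$ and $b_k(E)>0$.
Let $G\subset E$ be the first Harder--Narasimhan factor in $\cA_k$ for $\mu_{k-1}$, and let $t$ be its slope.
It suffices to show $t\leq s$, so assume $t>s$.
We have $G\in\cF_k\subset\cA_{k+1}$.
In $\cA_{k+1}$, the map $G\to E$ has kernel $K=H^{-1}_{k+1}(E/G)\in\cT_k[-1]$ and a non-zero image $I$.
As $E$ is semistable, $b_{k+1}(I)>0$.
So $b_{k+1}(G)>0$, which by (A2) implies $b_k(G)>0$, and $t$ is finite.
Now $f_t(G)\geq0$, while $f_t(K)\leq0$ because $t>0$.
Hence $f_t(I)\geq0$, that is $\mu_k(I)\geq t>s$, a contradiction.

Suppose $s<0$, so that $E[1]\in\cT_k$ and $b_k(E)<0$.
Let $E[1]\to G[1]$ be the last Harder--Narasimhan factor in $\cA_k$, and let $t$ be its slope.
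Since $t\leq b_{k-1}(E)/b_k(E)$, it suffices to show $t\geq s$, so assume $t<s$.
We have $G\in\cT_k[-1]\subset\cA_{k+1}$.
The cone of $E\to G$ lies in $\cA_k$, so in $\cA_{k+1}$ this map has cokernel $Q\in\cF_k$.
Its image $I$ is a non-zero object of $\cT_k[-1]$, so $b_{k+1}(I)>0$.
Now $f_t(G)\leq0$, while $f_t(Q)\geq0$ because $t<0$.
Hence the quotient $I$ of $E$ has $\mu_k(I)\leq t<s$, again a contradiction.
\end{proof}

\section{Boundedness}
Call a set of complexes \emph{bounded} if their cohomology sheaves lie in a fixed finite range of degrees and form a bounded family.
\begin{thrm}\label{bounded}
Let $0\leq k<n$.
The set of $\mu_k$-semistable objects with finite slope and fixed Hilbert polynomial is bounded.
\end{thrm}
The number $h^i_j(E)$ behaves like the dimension of the $i$th cohomology of $E$ on a linear section of codimension $j$.
This allows us to imitate Mumford's regularity argument \cite[Lecture 14]{mumford} without choosing any hyperplanes.

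\subsection{Regularity}
\begin{lem}\label{regular}
Let $0\leq j<n$ and $E\in D^b(X)$.
\begin{enumerate}
\item For all $i$ we have $h^i_j(E)\leq h^i_j(E(-1))+h^i_{j+1}(E)$.
\item If $E\in D_{j+1}^{\leq0}$, then $E(t)\in D_j^{\leq0}$ for $t>h_j(E)$.
\item If $E\in D_{j+1}^{\geq0}$ and $\Hom(F,E)=0$ for all $F\in\Coh_{\leq j}(X)$, then $E(-t)\in D_j^{\geq1}$ for $t>2h_j(E)$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), let $G=H^i_j(E)$.
Then $G(-1)$ has $\cA_j$-cohomology in degrees $0,1$, and $G$ has $\cA_{j+1}$-cohomology in degrees $-1,0$.
Therefore
\[
b_j(G)=b_j(G(-1))+b_{j+1}(G)\leq h^0_j(G(-1))+h^0_{j+1}(G),
\]
and Lemma \ref{degenerate} bounds the two terms as claimed.

For (2), let $t\geq0$.
As $E(t)\in D_{j+1}^{\leq0}$, we have $E(t)\in D_j^{\leq1}$ and $Q_t=H^1_j(E(t))\in\cT_j$.
In particular $Q_{t+1}(-1)\in\cA_j$.
Twisting the truncation triangle of $E(t+1)$ by $\cO(-1)$ shows that $Q_{t+1}(-1)$ is a quotient of $Q_t$.
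If $Q_{t+1}\neq0$, it follows that
\[
b_j(Q_t)\geq b_j(Q_{t+1}(-1))>b_j(Q_{t+1})\geq0.
\]
So $Q_t=0$ for $t>b_j(Q_0)$.

For (3), let $t\geq0$.
We have $E(-t)\in D_j^{\geq0}$ and $P_t=H^0_j(E(-t))\in\cF_j$.
Moreover $P_{t+1}=H^0_j(P_t(-1))$.
Lemma \ref{mesh}(2) gives an exact sequence $0\to P_{t+1}(1)\to P_t\to R_t\to0$ in $\cA_j$, with $R_t(-1)\in\cA_j[-1]$.
Thus $P_{t+1}(1)\in\cF_j$, and
\[
b_j(P_t)-b_j(P_{t+1})=b_j(R_t)+b_{j+1}(P_{t+1}(1))\geq0.
\]
If equality holds, then $R_t=0$ by (A2), so $P_{t+1}=P_t(-1)$ and $b_{j+1}(P_t)=0$.
If it holds for both $t$ and $t+1$, then $b_{j+1}(P_t)=b_{j+2}(P_t)=0$.
In that case $P_t\in\Coh_{\leq j}(X)$ by Lemma \ref{massless}, and $P_t=0$ by hypothesis.
So $b_j(P_t)$ drops at least once in every two steps, until $P_t$ vanishes.
\end{proof}

\subsection{Back to sheaf cohomology}
The next lemma is a mass--Hom bound of the kind proved in \cite[Theorem 1.3]{lll}.
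Since our mass is defined differently, we give a direct argument.
\begin{lem}\label{hom}
For each $t$ there is a constant $C$ such that $\dim\HH^*(E(t))\leq C\|E\|_0$ for all $E\in D^b(X)$.
\end{lem}
\begin{proof}
We claim that, for $T\gg0$ and all $E\in\cA_0$,
\begin{equation}\label{vanishing}
\HH^i(E(-T))=0\ \text{ for }i<0,\qquad\HH^i(E(T))=0\ \text{ for }i>0.
\end{equation}
The first part holds because $\cO_X(T)\in\cA_0$.
For the second, let $\omega$ be the dualizing complex, so that $\Hom(E,\omega[-i])=\HH^i(E)^*$.
We have $\omega[-n]\in D_n^{\geq0}$, and sheaves of dimension at most $j$ admit no non-zero map to a twist of $\omega[-j-1]$.
By Lemma \ref{regular}(3) and descending induction on $j$, we get $\omega(-T)[-j]\in D_j^{\geq0}$ for $T\gg0$.
The case $j=0$ proves the claim.

Let $x_0,\dots,x_N$ be the coordinates of $\PP^N$.
Say a linear form $x$ \emph{kills} $E$ if $x\colon E\to E(1)$ is zero in $D^b(X)$.
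It then kills the truncations of $E$ with respect to $\cA_0$.
Indeed, $x\colon\tau^{\leq0}E\to(\tau^{\leq0}E)(1)$ factors through $(\tau^{\geq1}E)(1)[-1]\in D_0^{\geq1}$, so it vanishes, and the argument for $\tau^{\geq1}E$ is dual.

We prove the lemma for objects killed by $x_r,\dots,x_N$, by induction on $r$.
For $r=0$ these objects are zero, and $r=N+1$ is the general case.
Let $E$ be killed by $x_{r+1},\dots,x_N$.
By \eqref{additive} we may assume $E\in\cA_0$.
Let $E'$ be the tensor product of $E$ with the complex $x_r\colon\cO(-1)\to\cO$.
It is killed by $x_r,\dots,x_N$, and $\|E'\|_0$ is bounded by a multiple of $\|E\|_0$ by Lemma \ref{mass}.
Take $T\geq|t|$ as in \eqref{vanishing}.
The triangles $E(u-1)\to E(u)\to E'(u)$ give
\[
\sum_{i\neq0}\dim\HH^i(E(t))\leq2\sum_{|u|\leq T}\dim\HH^*(E'(u)),
\]
which is bounded by a multiple of $\|E\|_0$ by induction.
So is $|\chi(E(t))|$, by (B2) and Lemma \ref{mass}, and this takes care of $\HH^0$.
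\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
Let $E$ range over the set in question.
By (B2), the numbers $b_j(E(t))$ do not depend on $E$.
We show, by descending induction on $j\leq k$, that $\|E\|_j$ is bounded and that $E(t_j)\in D_j^{\leq0}$ for some $t_j\geq0$ independent of $E$.

For $j=k$ this follows from Lemmas \ref{cuts} and \ref{regular}(2).
Sheaves of dimension at most $k$ have infinite slope, so they admit no non-zero map to $E$.
By Lemma \ref{regular}(3), there is a $u<0$ independent of $E$ with $E(u)\in D_k^{\geq1}$.

Now let $j<k$, and let $t$ be $t_{j+1}$ or $t_{j+1}+1$.
Since $D_k^{\geq1}\subset D_j^{\geq1}$, Lemma \ref{regular}(1) gives
\[
\sum_{i\leq0}h^i_j(E(t))\leq\sum_{u<v\leq t}h_{j+1}(E(v)),
\]
and the right-hand side is bounded by induction and Lemma \ref{mass}.
We have $E(t)\in D_{j+1}^{\leq0}\subset D_j^{\leq1}$, and the alternating sum of the $h^i_j(E(t))$ is the fixed number $b_j(E(t))$.
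Hence $h^1_j(E(t))$ is bounded too.
Lemma \ref{mass} now bounds $\|E\|_j$, and Lemma \ref{regular}(2), applied to $E(t_{j+1})$, provides $t_j$.

Thus $\|E\|_0$ is bounded, and by Lemma \ref{hom} so is $\dim\HH^*(E(-j))$ for $0\leq j\leq N$.
The cohomology sheaves of $E$ lie in degrees $-n,\dots,0$, by Theorem \ref{main}(3).
By Beilinson's theorem \cite{beilinson}, $\iota_*E$ is represented by a complex whose $p$th term is
\[
\bigoplus_{j=0}^N\HH^{p+j}(E(-j))\otimes\Omega^j_{\PP^N}(j).
\]
There are finitely many possibilities for these terms, and the differentials vary in a scheme of finite type.
By generic flatness and noetherian induction, the cohomology sheaves form a bounded family.
\end{proof}

\section{Gabriel's theorem revisited}
If two varieties are isomorphic outside subsets of dimension less than $k$, their categories $\cC_k$ are equivalent.
So one category $D^b(\cC_k(X))$ receives stability conditions from every projective model of this kind.
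We finish by showing that different normal models give different stability conditions.
The case $k=0$ is Gabriel's theorem \cite{gabriel}.
\begin{thrm}\label{gabriel}
Let $X$ and $X'$ be normal projective varieties, and let $1\leq k<n=\dim X$.
Let $Z_k$ and $Z_k'$ be the central charges attached to any two projective embeddings.
If $\Phi\colon\cC_k(X)\to\cC_k(X')$ is a $\mathbf C$-linear equivalence and $Z_k'\circ\Phi$ is a positive multiple of $Z_k$, then the birational map underlying $\Phi$ is an isomorphism $X\simeq X'$.
\end{thrm}
\begin{proof}
By \cite[Theorems 3.7 and 4.1]{cp}, we have $\Phi(E)=f_*(E|_U)\otimes L$.
Here $f\colon U\to U'$ is an isomorphism of open subsets whose complements have dimension less than $k$, and $L$ is a line bundle on $U'$.
Let $\Gamma\subset X\times X'$ be the closure of the graph of $f$, and let $H,H'$ be the two hyperplane classes pulled back to $\Gamma$.
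They are nef and big, so the numbers $s_j=H^{n-j}H'^j$ are positive.

Let $E_{p,q}$ be a coherent extension to $X$ of $\cO_U(p)\otimes f^*\cO_{U'}(q)$, and put $c=n-k$.
A general linear section of $X$ of codimension $k$ is contained in $U$.
By asymptotic Riemann--Roch on this section, $b_k(E_{p,q})$ is a polynomial in $p,q$ whose leading form is a positive multiple of $H^k(pH+qH')^c$.
In the same way, the leading form of $b'_k(\Phi(E_{p,q}))$ is a positive multiple of $H'^k(pH+qH')^c$.
Comparing coefficients, $s_{j+k}/s_j$ is independent of $j$ for $0\leq j\leq c$.

The ratios $\rho_j=s_{j+1}/s_j$, for $0\leq j<n$, are non-increasing by the Khovanskii--Teissier inequalities \cite[Example 1.6.4]{laz}.
We have just seen that $\rho_{j+k}=\rho_j$ for $0\leq j<c$, so they all have the same value $\rho$.
The class $D=H'-\rho H$ and the ample class $A=H+H'$ then satisfy $DA^{n-1}=D^2A^{n-2}=0$.
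By the Hodge index theorem \cite[Theorem 9.6.3]{kleiman}, $D$ is numerically trivial, so both $H$ and $H'$ are ample on $\Gamma$.
The two projections from $\Gamma$ are thus finite and birational, and by normality they are isomorphisms.
\end{proof}

\end{document}
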